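\documentclass[11pt]{article}
\usepackage[margin=1.2in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{corollary}{Corollary}[section]
\theoremstyle{definition}
\newtheorem{remark}{Remark}[section]
\newcommand{\E}{\mathbb{E}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\Ps}{\mathsf{P}_*}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Hess}{Hess}
\DeclareMathOperator{\Cov}{Cov}
\DeclareMathOperator{\MaxCut}{MaxCut}
\DeclareMathOperator{\MaxBis}{MaxBis}
\DeclareMathOperator{\MinBis}{MinBis}

\begin{document}

\title{Error Bounds for Expected Maxima via Exchangeable Pairs with
Applications to Extremal Cuts of Sparse Random Graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}
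\maketitle

\noindent{\bf Abstract:} Dembo, Montanari and Sen proved that the maximum cut
of a random graph with $n$ vertices and average degree $d$ has
$n(d/4+\Ps\sqrt{d/4}+o(\sqrt d))$ edges, where $\Ps$ is the ground state energy
of the Sherrington--Kirkpatrick model. The available bounds on the error grow
with $d$. We prove that the error tends to zero polynomially in $d$, so that the
expansion has no constant term. This holds for Erd\H{o}s--R\'enyi and random
regular graphs, and also for the maximum and minimum bisection. The proof rests
on a general comparison of expected maxima. In it, the symmetry argument of Fang
and Koike for exchangeable pairs removes the third-order remainder, and
Pr\'ekopa's theorem bounds the fourth-order one by a Fisher information.

\medskip
\noindent{\bf AMS 2020 subject classification:} 05C80, 60C05, 60F05, 82B44

\noindent{\bf Keywords and phrases:} Exchangeable pairs, maximum cut, minimum
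bisection, random regular graph, spin glass, Stein's method

\section{Introduction and Main Results}

Let $T$ be a finite set, $W=(W_t)_{t\in T}$ a centered random vector, and $Z$ a
centered Gaussian vector with the same covariance matrix. The expected maxima of
$W$ and $Z$ are usually compared through the soft maximum
\begin{equation}\label{soft}
F_\beta(w):=\frac1\beta\log\sum_{t\in T}e^{\beta w_t},\qquad
0\le F_\beta(w)-\max_t w_t\le\frac{\log|T|}{\beta}.
\end{equation}
Suppose that $W=\sum_{k=1}^M\xi_kb_k$, where the $\xi_k$ are independent
standardized variables with bounded third absolute moments and
$\|b_k\|_\infty\le\rho$. Then Lindeberg's method gives
\begin{equation}\label{lind}
|\E F_\beta(W)-\E F_\beta(Z)|\le C\beta^2\rho^3M
\end{equation}
(cf.\ Talagrand (2002), Chatterjee (2005) and Carmona and Hu (2006)).

With a comparison of this type, Dembo, Montanari and Sen (2017) proved that a
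random graph $\Gamma$ with $n\to\infty$ vertices and average degree $d$
satisfies, with high probability,
\begin{equation}\label{dms}
\frac{\MaxCut(\Gamma)}{n}=\frac d4+\Ps\sqrt{\frac d4}+o(\sqrt d),
\end{equation}
where $\Ps\approx0.7632$ is the Parisi constant. The method has been extended to
hypergraph problems (Sen (2018)), to $K$-SAT (Panchenko (2018)) and to general
constraint satisfaction problems (Jones, Marwaha, Sandhu and Shi (2023)). A
third-order estimate like \eqref{lind} gives the error $O(d^{1/3})$ in
\eqref{dms}, and we know of no better bound in the literature.

In particular, it has been open whether \eqref{dms} misses a term of constant
order. The question goes back to the physics literature. Replica calculations
with finitely many steps of symmetry breaking do produce such a term
(Goldschmidt and De Dominicis (1990)). Parisi and Tria (2002) argued that it is
an artifact of those approximations, in agreement with the simulations of
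Boettcher (2003). We prove that there is no such term: the error in \eqref{dms}
is $O(d^{-1/96})$ (Theorem~\ref{t:cut}).

The entries of a sparse adjacency matrix are strongly skewed, and a constant term
is exactly what their third moments could contribute. To get past them we use the
idea of Fang and Koike (2022), who showed that the symmetry of an exchangeable
pair turns a third-order remainder into a fourth-order one, whatever the third
moments are.

\medskip
\textbf{Basic setting.}\quad Let $|T|\ge2$, and let $W,W',Y,Y'$ be bounded random
vectors in $\R^T$ such that
\begin{equation}\label{pair}
\mathcal L(W,W',Y,Y')=\mathcal L(W',W,Y',Y),\qquad D:=W'-W=Y-Y'.
\end{equation}
One may think of $Y$ as the part that is added to $W$ and of $Y'$ as the part
that is removed. Let $\Sigma$ be a positive semidefinite matrix and
$\cG\supset\sigma(W)$ a $\sigma$-algebra. We assume that
\begin{equation}\label{cond}
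\E[D|\cG]=-\lambda(W+R),\qquad \|Y\|_\infty\le\rho,\qquad
\E[YY^\top|\cG]\preceq K\lambda\Sigma
\end{equation}
for positive constants $\lambda,\rho,K$. The first condition is the approximate
linearity of Reinert and R\"ollin (2009). Put
\[
\cE:=\frac1{2\lambda}\E[DD^\top|\cG]-\Sigma,
\]
and let $Z\sim N(0,\Sigma)$ be independent of everything else. Given $a\in\R^T$,
$\beta>0$ and $s\in(0,1)$, we write $\langle\cdot\rangle_s$ for the average over
independent samples $t^1,t^2$ from the Gibbs measure with weights proportional to
$\exp\{\beta(a_t+\sqrt{1-s}\,W_t+\sqrt s\,Z_t)\}$.

\begin{theorem}[Soft maximum bound]\label{t:main}
In the basic setting, let $a\in\R^T$, $0<\beta\le1/\rho$ and $0<\gamma<1$. Then
\begin{multline}\label{main}
|\E F_\beta(a+W)-\E F_\beta(a+Z)|\le\E\|R\|_\infty
+\frac\beta2\int_0^1\big|\E\langle\cE_{t^1t^1}-\cE_{t^1t^2}\rangle_s\big|\,ds\\
+C_\gamma\frac{\beta^3\rho^4}{\lambda}
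\left(\frac{K\lambda\log|T|}{\beta^2\rho^2}\right)^{\gamma},
\end{multline}
where $C_\gamma$ depends only on $\gamma$.
\end{theorem}

\begin{remark}
Without the factor in parentheses, \eqref{main} is what the argument of Fang and
Koike (2022) gives for $F_\beta$. Chernozhukov, Chetverikov, Kato and Koike
(2022) used that argument in central limit theorems over rectangles; see Aronow
and Lopatto (2026) for recent work in that direction. The extra factor is the new
part. In our applications it is of order $\beta^{-2\gamma}$, so the last term
grows almost linearly in $\beta$ instead of cubically.
\end{remark}

\textbf{Sums of independent random vectors.}\quad Let $W=\sum_{k=1}^MX_k$, where
the $X_k$ are independent and centered with $\|X_k\|_\infty\le\rho$, and let
$\Sigma=\Cov(W)$. Pick an index uniformly at random, let $Y'$ be the
corresponding summand, and replace it by an independent copy $Y$. Then
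\eqref{pair} and \eqref{cond} hold with $\cG=\sigma(X_1,\dots,X_M)$ and
\begin{equation}\label{indep}
\lambda=\frac1M,\qquad R=0,\qquad K=1,\qquad
\cE=\frac12\Big(\sum_{k=1}^MX_kX_k^\top-\Sigma\Big).
\end{equation}
Thus skewness enters \eqref{main} only through an average over two samples. This
form is what lets us show that it does not affect extremal cuts.

\section{Applications}

We give two applications of Theorem~\ref{t:main}, both proved in
Section~\ref{s:apps}. Let $G$ be a symmetric $n\times n$ matrix with independent
entries $G_{ij}\sim N(0,(1+1_{\{i=j\}})/n)$ for $i\le j$. For a symmetric matrix
$B$ and $\sigma\in\{\pm1\}^n$, put $H^B(\sigma):=\frac12\sigma^\top B\sigma$. Then
$H^G$ is the Sherrington--Kirkpatrick (SK) Hamiltonian, and
\[
\Ps:=\lim_{n\to\infty}\frac1n\E\max_\sigma H^G(\sigma).
\]
The limit exists by Guerra and Toninelli (2002); see Auffinger and Chen (2017)
for a formula. We use only its existence.

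\subsection{Extremal cuts of sparse random graphs}

The size of a cut is the number of edges between its two sides. A bisection is a
cut whose sides differ in cardinality by at most one. We write $\MaxCut$,
$\MaxBis$ and $\MinBis$ for the sizes of the largest cut, the largest bisection
and the smallest bisection.

\begin{theorem}\label{t:cut}
There is an absolute constant $C$ with the following property. Fix $d\ge3$. Let
$\Gamma$ be the Erd\H{o}s--R\'enyi graph $G(n,d/n)$ or, if $d$ is an integer and
$nd$ is even, a uniformly random $d$-regular graph on $n$ vertices. Then, with
probability tending to one as $n\to\infty$,
\begin{align*}
\Big|\frac{\MaxCut(\Gamma)}n-\frac d4-\Ps\sqrt{\frac d4}\Big|&\le Cd^{-1/96},\\
\Big|\frac{\MinBis(\Gamma)}n-\frac d4+\Ps\sqrt{\frac d4}\Big|&\le Cd^{-1/96}.
\end{align*}
The first bound also holds for $\MaxBis(\Gamma)$.
\end{theorem}

Zdeborov\'a and Boettcher (2010) conjectured that the maximum cut and the minimum
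bisection of a random regular graph add up to the number of edges, up to $o(n)$.
Dembo, Montanari and Sen (2017) proved this up to $o(\sqrt d)\,n$. Adding the two
estimates above shows that the discrepancy per vertex tends to zero with $d$.

\begin{corollary}
In the setting of Theorem~\ref{t:cut}, with probability tending to one,
\[
\Big|\MaxCut(\Gamma)+\MinBis(\Gamma)-\frac{nd}2\Big|\le 2Cd^{-1/96}n.
\]
\end{corollary}

\textbf{On the order of the error.}\quad Theorem~\ref{t:cut} determines the
expansion through the constant term, but not the order of the next term. We have
not optimized the exponent $1/96$, and the physics literature cited above points
to $d^{-1/2}$. Nor do we prove the conjecture of Zdeborov\'a and Boettcher for
fixed $d$.

\subsection{The SK model with random signs}

Let $\varepsilon_{ij}$, $i<j$, be independent uniform signs, and put
$W_\sigma=n^{-1/2}\sum_{i<j}\varepsilon_{ij}\sigma_i\sigma_j$. The fourth-order
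version of \eqref{lind} shows that the expected maxima of $W$ and $H^G$ differ by
$O(n^{3/4})$ (cf.\ Talagrand (2002)). Theorem~\ref{t:main} brings the exponent
down to nearly $1/3$.

\begin{theorem}\label{t:sk}
For every $\epsilon>0$ there is a constant $C_\epsilon$ such that, for all $n$,
\[
\big|\E\max_\sigma W_\sigma-\E\max_\sigma H^G(\sigma)\big|
\le C_\epsilon n^{1/3+\epsilon}.
\]
\end{theorem}

\section{Proofs}

Throughout, $C$, $c$ and the constants implied by $O(\cdot)$ are absolute. We
write $|\cdot|$ for the Euclidean norm and $\partial_x$ for the derivative in the
direction $x$.

\subsection{Proofs of main results}

The extra factor in \eqref{main} comes from the following lemma. We use the
theorem of Pr\'ekopa (1973) that marginals of log-concave functions are
log-concave. Its application to choice probabilities, such as the $p_t$ below, is
classical (cf.\ Caplin and Nalebuff (1991)).

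\begin{lemma}\label{l:fisher}
Let $V$ be any Gaussian vector in $\R^T$. Put $f(w)=\E F_1(w+V)$ and
$p_t=\partial f/\partial w_t$, and define the nonnegative quadratic form
\[
I_w(x):=\sum_{t\in T}\frac{(\partial_xp_t(w))^2}{p_t(w)}.
\]
Then, for all $w,x,y\in\R^T$ and $0<\gamma<1$,
\begin{itemize}
\item[(a)] $I_{w+y}(x)\le e^{4\|y\|_\infty}I_w(x)$;
\item[(b)] $|\partial_x^4f(w)|\le C_\gamma\|x\|_\infty^{4-2\gamma}I_w(x)^\gamma$;
\item[(c)] $\E I_w(V-\E V)\le2\log|T|$.
\end{itemize}
\end{lemma}

\begin{proof}
Let $\pi_t(w)=e^{w_t}/\sum_{t'}e^{w_{t'}}$, so that $p_t(w)=\E\pi_t(w+V)$. Write
$V=\E V+Lg$ with $g$ standard Gaussian. Since $\pi_t$ is log-concave,
$\ell_t:=\log p_t$ is concave by Pr\'ekopa's theorem. We have
$|\partial_y\log\pi_t|\le2\|y\|_\infty$ and
$\partial_y^2\log\pi_t\ge-\|y\|_\infty^2$. Mixtures of log-convex functions are
log-convex, so both bounds pass to $\ell_t$:
\begin{equation}\label{ell}
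|\partial_y\ell_t|\le2\|y\|_\infty,\qquad
-\|y\|_\infty^2\le\partial_y^2\ell_t\le0.
\end{equation}
Now $\partial_x^2p_t=p_t\{(\partial_x\ell_t)^2+\partial_x^2\ell_t\}$, and these
numbers add up to zero because $\sum_tp_t=1$. As all $\partial_x^2\ell_t$ have the
same sign,
\begin{equation}\label{key}
\sum_tp_t|\partial_x^2\ell_t|=\sum_tp_t(\partial_x\ell_t)^2=I_w(x).
\end{equation}

(a) Concavity and \eqref{ell} give
$|\partial_x\partial_y\ell_t|\le\|y\|_\infty|\partial_x^2\ell_t|^{1/2}$.
Differentiating in $w$ and using \eqref{key} and the Cauchy--Schwarz inequality,
we get
\[
|\partial_yI_w(x)|=\Big|\sum_tp_t\{\partial_y\ell_t\,(\partial_x\ell_t)^2
+2\partial_x\ell_t\,\partial_x\partial_y\ell_t\}\Big|\le4\|y\|_\infty I_w(x).
\]
Integrating along the segment from $w$ to $w+y$ gives (a).

(b) By homogeneity we may assume $\|x\|_\infty=1$. Then $I:=I_w(x)\le4$. Let
$h(u)=\partial_x^3f(w+ux)$. Since $\partial_x^3f=\sum_tx_t\partial_x^2p_t$,
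\eqref{key} and (a) give $|h|\le2e^4I$ on $[-1,1]$. Fix an integer $k\ge2$ with
$1-1/k\ge\gamma$. The derivative $h^{(k)}$ is an expected cumulant of order $k+3$
of a variable bounded by one, so $|h^{(k)}|\le C_k$. For $0<\theta\le1$, the
Taylor polynomial of $h$ at $0$ of degree $k-1$ is therefore bounded by
$C_k(I+\theta^k)$ on $[-\theta,\theta]$. All norms on the polynomials of degree
less than $k$ are equivalent, so rescaling gives
$|h'(0)|\le C_k(I+\theta^k)/\theta$. Take $\theta=(I/4)^{1/k}$, or let
$\theta\to0$ if $I=0$.

(c) Put $b_t=\E[g\,\pi_t(w+V)]/p_t(w)$. Gaussian integration by parts shows that
the left side of (c) equals $\sum_tp_t|b_t|^2$. By Jensen's inequality and
$\pi_t\le1$,
\[
e^{|b_t|^2}\le\E[e^{b_t\cdot g}\pi_t(w+V)]/p_t\le e^{|b_t|^2/2}/p_t.
\]
Hence $\sum_tp_t|b_t|^2\le2\sum_tp_t\log(1/p_t)\le2\log|T|$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:main}]
Let $\varphi(s)=\E F_\beta(a+\sqrt{1-s}\,W+\sqrt s\,Z)$. Fix $s\in(0,1)$, and put
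$\alpha=\sqrt{1-s}$ and $h(w)=\E F_\beta(a+w+\sqrt s\,Z)$. By Gaussian integration
by parts,
\begin{equation}\label{phi}
\varphi'(s)=\frac12\E\tr(\Sigma\Hess h(\alpha W))
-\frac1{2\alpha}\E[W\cdot\nabla h(\alpha W)].
\end{equation}
Exchangeability gives $\E[D\cdot(\nabla h(\alpha W')+\nabla h(\alpha W))]=0$.
With $\psi(u):=\partial_D^2h(\alpha W+u\alpha D)$, the linearity condition then
yields
\[
2\lambda\E[(W+R)\cdot\nabla h(\alpha W)]
=\E[D\cdot(\nabla h(\alpha W')-\nabla h(\alpha W))]
=\alpha\E\int_0^1\psi(u)\,du.
\]
Next comes the symmetry argument of Fang and Koike (2022), which we phrase through
the trapezoidal rule. Exchanging $W$ and $W'$ exchanges $\psi(0)$ and $\psi(1)$,
so these have the same mean. Hence the term involving $\psi'$ drops out, and
\[
\Big|\E\int_0^1\psi(u)\,du-\E\psi(0)\Big|
=\Big|\E\Big[\int_0^1\psi(u)\,du-\frac{\psi(0)+\psi(1)}2\Big]\Big|
\le\frac1{12}\E\sup_{[0,1]}|\psi''|.
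\]
Also, $\E\psi(0)=2\lambda\E\tr((\Sigma+\cE)\Hess h(\alpha W))$. The gradient of
$h$ is a probability vector, and
$\Hess F_\beta=\beta(\mathrm{diag}(\pi)-\pi\pi^\top)$, where $\pi$ is the Gibbs
measure. Substituting in \eqref{phi}, we obtain
\begin{equation}\label{phi2}
|\varphi'(s)|\le\frac{\E\|R\|_\infty}{2\alpha}
+\frac\beta2\big|\E\langle\cE_{t^1t^1}-\cE_{t^1t^2}\rangle_s\big|
+\frac1{48\lambda}\E\sup_{[0,1]}|\psi''|.
\end{equation}

Apply Lemma~\ref{l:fisher} with $V=\beta(a+\sqrt s\,Z)$, so that
$h(w)=f(\beta w)/\beta$. For $u\in[0,1]$, the point $w_u=\beta\alpha(W+uD)$ is
within $2\beta\rho\le2$ of both $w_0$ and $w_1$ in the supremum norm. By part (a),
\[
I_{w_u}(D)\le2I_{w_u}(Y)+2I_{w_u}(Y')\le C\{I_{w_0}(Y)+I_{w_1}(Y')\}.
\]
The last two terms have the same law by \eqref{pair}. Since $w_0$ is
$\cG$-measurable, \eqref{cond} and part (c) give
\[
\E I_{w_0}(Y)\le K\lambda\sup_w\E I_w(Z)\le\frac{2K\lambda\log|T|}{\beta^2s}.
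\]
Part (b) and Jensen's inequality now show that
\[
\E\sup_{[0,1]}|\psi''|\le C_\gamma\beta^3\rho^{4-2\gamma}
\Big(\frac{K\lambda\log|T|}{\beta^2s}\Big)^\gamma.
\]
Insert this in \eqref{phi2} and integrate over $s\in(0,1)$.
\end{proof}

\subsection{Proof of applications}\label{s:apps}

For $u\in\R^n$, put $m(u)=n^{-1}\sum_iu_i$ and $\bar u=u-m(u)\one$. Products of
vectors such as $\sigma^1\sigma^2$ are coordinatewise. For
$\sigma^1,\sigma^2\in\{\pm1\}^n$, we always write
\[
x=\sigma^1\sigma^2,\qquad q=m(x),\qquad \delta=(1-|q|)/2.
\]
Thus $\delta n$ is the size of the smaller of the sets $\{x=1\}$ and $\{x=-1\}$.
We shall use that
\begin{equation}\label{cov}
\Cov(u^\top Gv,\,u'^\top Gv')=\frac1n\{(u\cdot u')(v\cdot v')+(u\cdot v')(v\cdot u')\}.
\end{equation}
For $\eta\in\{\pm1\}^n$, the matrix $G^\eta:=(\eta_iG_{ij}\eta_j)$ has the same
law as $G$; this is the gauge symmetry of the SK model. We also recall that
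$\|G\|_{op}$ has bounded moments and exceeds $3$ with exponentially small
probability. Let $\cS_0=\{\sigma\in\{\pm1\}^n:|m(\sigma)|\le1/n\}$ be the set of
bisections.

We first collect some standard facts about the SK model.

\begin{lemma}\label{l:sk}
Let $\emptyset\ne\cS\subset\{\pm1\}^n$, and take all maxima, soft maxima and Gibbs
measures over $\cS$.
\begin{itemize}
\item[(a)] If $a$ is independent of $G$, the Gibbs measure of $a+\sqrt s\,H^G$ at
inverse temperature $\beta$ satisfies $\E\langle\delta\rangle\le1/(\beta\sqrt s)$.
\item[(b)] For $\beta\ge1$, we have
$\E F_\beta(H^G)-\E\max H^G\le\{n\log(e\beta)+\beta\}/\beta^2$.
\item[(c)] If $\cS\supset\cS_0$, then $\E\max H^G=\Ps n+o(n)$.
\end{itemize}
\end{lemma}

\begin{proof}
(a) By \eqref{cov} and Gaussian integration by parts,
\[
\frac{\beta\sqrt s\,n}2\,\E\langle1-q^2\rangle=\E\langle H^G\rangle\le\E\max H^G\le n.
\]
It remains to note that $\delta\le(1-q^2)/2$.

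(b) We have $F_\beta=\langle H^G\rangle+\mathrm{Ent}/\beta$, where $\mathrm{Ent}$
is the entropy of the Gibbs measure. Given $G$ and $\sigma^2$, the sample
$\sigma^1$ is determined by one sign and a set of size $\delta n$. Subadditivity
and concavity of entropy give
$\E\,\mathrm{Ent}\le\log2+nh_2(\E\langle\delta\rangle)$, where
$h_2(p)\le p\log(e/p)$ is the binary entropy. Now use (a).

(c) By gauge symmetry, a uniformly chosen maximizer over $\{\pm1\}^n$ is uniformly
distributed. Its expected Hamming distance to $\cS_0$ is thus $O(\sqrt n)$.
Flipping $k$ coordinates changes $H^G$ by at most $2\|G\|_{op}\sqrt{kn}$.
\end{proof}

The function $F_\beta(w)$ is convex in $1/\beta$ and tends to $\max w$ as
$\beta\to\infty$. Therefore $2F_\beta-F_{\beta/2}\le\max\le F_\beta$. Together with
Lemma~\ref{l:sk}(b), this shows that, for $2\le\beta\le n$ and any bounded random
vector $W$ indexed by $\cS$,
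\begin{equation}\label{zero}
|\E\max W-\E\max H^G|\le3\max_{b\in\{\beta/2,\beta\}}|\E F_b(W)-\E F_b(H^G)|
+\frac{Cn\log\beta}{\beta^2}.
\end{equation}

\begin{proof}[Proof of Theorem~\ref{t:sk}]
We may assume $n\ge8$. Use \eqref{indep} with $M=\binom n2$ and $\rho=n^{-1/2}$.
Here $\cE=0$ because $\varepsilon_{ij}^2=1$. The Gaussian counterpart of $W$ is
$H^G-\frac12\tr G$, which has the same expected soft maxima as $H^G$. For
$\beta\le\sqrt n$, the right side of \eqref{main} is at most
$C_\gamma\beta^{3-2\gamma}$. Apply \eqref{zero} with $\beta=n^{1/3}$ and $\gamma$
close to one.
\end{proof}

The rest of the paper proves Theorem~\ref{t:cut}. We treat the two models
together. Let $N=2\lfloor nd/2\rfloor$. Group the elements of $[N]$ into fixed
pairs $\{k,k^*\}$, and consider the multigraph with the $N/2$ edges
$\{V_k,V_{k^*}\}$, where
\begin{itemize}
\item in the \emph{independent model}, $V_1,\dots,V_N$ are i.i.d.\ uniform on $[n]$;
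\item in the \emph{regular model}, $(V_1,\dots,V_N)$ is a uniformly random sequence
in which every vertex occurs $d$ times.
\end{itemize}
The first multigraph can be coupled with $G(n,d/n)$ so that they differ in $o(n)$
edges with high probability. The second is the configuration model. It is simple
with probability bounded away from zero, and it is then uniform (Bollob\'as
(1980)). So it suffices to prove the theorem for these multigraphs. From now on
$d$ stands for $N/n$, which changes it by $O(1/n)$.

We assume that $d$ exceeds a large absolute constant, since otherwise the theorem
is trivial, and that $n$ is large in terms of $d$. Every $o(\cdot)$ refers to
$n\to\infty$ and is uniform in all parameters other than $d$. Put
\[
r=d^{-1/2},\qquad A_{ij}=\#\{k:V_k=i,\ V_{k^*}=j\},\qquad
J=r\Big(A-\frac dn\one\one^\top\Big).
\]
Then $\one^\top J\one=0$, and the size of the cut defined by $\sigma$ is
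\begin{equation}\label{cut}
\frac{nd}4(1-m(\sigma)^2)-\frac{\sqrt d}2H^J(\sigma).
\end{equation}
Let $\cS_1=\{\sigma\in\{\pm1\}^n:|m(\sigma)|\le8r\}$. We shall show that, for
$\cS\in\{\cS_0,\cS_1\}$ and either sign,
\begin{equation}\label{goal}
\big|\E\max_{\cS}(\pm H^J)-\Ps n\big|\le Cr^{49/48}n.
\end{equation}

\begin{lemma}\label{l:disc}
The following three properties hold on an event $\Omega$ of probability $1-o(1)$.
\begin{itemize}
\item[(a)] $|u^\top Jv|\le3n$ for all $u,v\in[-1,1]^n$.
\item[(b)] $|\bar x^\top J\bar x|\le Cn(\delta^{4/3}+r^2)$ for all $x\in\{\pm1\}^n$.
\item[(c)] Every maximum cut belongs to $\cS_1$.
\end{itemize}
\end{lemma}

\begin{proof}
Partition $[n]$ into at most four classes. In the regular model, the sequence of
classes of $V_1,\dots,V_N$ has the law of that sequence in the independent model,
conditioned on each class occurring exactly its expected number of times. The
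conditioning event has probability at least $(N+1)^{-4}$. So tail bounds for a
fixed pair $u,v\in\{\pm1\}^n$, or a fixed $x$, pass from the independent model to
the regular one at the cost of a factor $(N+1)^4$. We work in the independent
model.

(a) It suffices to consider the $4^n$ pairs of sign vectors. For each of them,
$u^\top Jv/r$ is a sum of $N/2$ independent centered variables with range of
length at most $4$. By Hoeffding's inequality, the bound fails with probability at
most $2e^{-9n/4}$.

(b) We have $\bar x=\pm2(1_S-\delta\one)$ with $|S|=\delta n$, and we may assume
$\delta>0$. Then $\bar x^\top J\bar x/(8r)$ is a sum of $N/2$ independent centered
variables, each bounded by one and of variance at most $\delta^2$. By Bernstein's
inequality,
\[
|\bar x^\top J\bar x|\le8\delta\sqrt{nz}+8rz
\]
except with probability $2e^{-z}$. The choice $z=\delta n\log(e/\delta)+6\log N$
allows a union bound over $S$. Finally, $\delta^{3/2}\sqrt{\log(e/\delta)}$ and
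$r\delta\log(e/\delta)\le Cr\delta^{3/4}$ are both at most $C(\delta^{4/3}+r^2)$.

(c) Let $\sigma$ be a maximum cut with $m(\sigma)\ge0$, and let $S=\{\sigma=1\}$.
Moving a single vertex cannot enlarge the cut, so $(A\sigma)_i\le A_{ii}$ for
$i\in S$. In both models $\E\tr A\le d$, so $\tr A\le\sqrt d\,n$ with probability
$1-o(1)$. By (a),
\[
\tfrac12dn\,m(\sigma)-3\sqrt d\,n\le1_S^\top A\sigma\le\sqrt d\,n,
\]
which gives $m(\sigma)\le8r$.
\end{proof}

We next construct the exchangeable pairs. Call a family of matrices
$(\Phi_t)_{t\in T}$, $2\le|T|\le4^n$, \emph{admissible} if each $\Phi_t$ is a sum
of at most three matrices $b(uv^\top+vu^\top)$ with $|b|\le1$, $u,v\in[-2,2]^n$ and
$|m(u)|\le8r$. In the regular model we also require $|m(v)|\le8r$. For such a
family, put
\[
W_t=\tfrac12\tr(J\Phi_t),\qquad Z_t=\tfrac12\tr(G\Phi_t),\qquad
\Sigma_{tt'}=\Cov(Z_t,Z_{t'})=\frac{\tr(\Phi_t\Phi_{t'})}{2n},
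\]
where $G$ is independent of $J$.

\begin{lemma}\label{l:pair}
For every admissible family, the basic setting holds with $\lambda\in\{2/N,4/N\}$,
$\rho=48r$, $K=2$ and $\|R\|_\infty\le Cr$. The entries of $\cE$ are always $O(n)$,
and they are $O(rn)$ on $\Omega$. If $T\subset\cS_1$ and
$\Phi_\sigma=\pm\sigma\sigma^\top$ with a common sign, then on $\Omega$
\begin{equation}\label{fine}
\cE_{\sigma^1\sigma^2}=\frac r4\,x^\top Jx+O(r^2n).
\end{equation}
\end{lemma}

\begin{proof}
Let $\cG=\sigma(V_1,\dots,V_N)$. Write $\Phi(i,j)\in\R^T$ for the vector of
$(i,j)$ entries and $\bar\Phi$ for its average over $[n]^2$. Then
$W=\frac r2\sum_k\{\Phi(V_k,V_{k^*})-\bar\Phi\}$. Let $i,j$ be uniform on $[n]$ and
$k,l$ uniform on $[N]$, all independent of each other and of $\cG$. Note that
$\E[\Phi(i,j)\Phi(i,j)^\top]=2\Sigma/n$ and $Nr^2=n$.

In the independent model, replace $(V_k,V_{k^*})$ by $(i,j)$, and take
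$Y=r\Phi(i,j)$ and $Y'=r\Phi(V_k,V_{k^*})$. Then \eqref{pair} and \eqref{cond}
hold with $\lambda=2/N$ and $R=0$, and
\[
\cE+\Sigma=\frac n4\E[\Delta\Delta^\top|\cG],\qquad
\Delta=\Phi(i,j)-\Phi(V_k,V_{k^*}).
\]
In the regular model, swap $V_k$ and $V_l$, and take
\begin{align*}
Y&=r\{\Phi(V_l,V_{k^*})+\Phi(V_k,V_{l^*})\}1_{\{l\ne k^*\}},\\
Y'&=r\{\Phi(V_k,V_{k^*})+\Phi(V_l,V_{l^*})\}1_{\{l\ne k^*\}}.
\end{align*}
The swap preserves the law of the sequence and exchanges $Y$ and $Y'$, which gives
\eqref{pair}. Given $\cG$, each of $(V_l,V_{k^*})$ and $(V_k,V_{l^*})$ is uniform
on $[n]^2$, and $l=k^*$ has probability $1/N$. Hence \eqref{cond} holds with
$\lambda=4/N$, $\|R\|_\infty\le Cr$ and $K=2$. Entrywise,
\begin{gather*}
\cE+\Sigma=\frac n8\E[\Delta\Delta^\top|\cG]+O(r^2),\\
\Delta=\Phi(V_l,V_{k^*})+\Phi(V_k,V_{l^*})-\Phi(V_k,V_{k^*})-\Phi(V_l,V_{l^*}).
\end{gather*}
In both models the entries of $\cE$ are therefore $O(n)$.

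For $u,v\in\R^n$, put
\[
P(u,v):=\E[u_{V_k}v_{V_{k^*}}|\cG]=m(u)m(v)+\frac rn\,u^\top Jv.
\]
On $\Omega$, the last term is $O(r)$ when $u$ and $v$ have bounded entries. Each
entry of $\Delta\Delta^\top$ is a sum of boundedly many products of functions of
single vertices. So on $\Omega$, its conditional mean changes by $O(r)$ if
$V_k,V_{k^*},V_l,V_{l^*}$ are replaced by independent uniform vertices. After this
replacement, the square of each of the two (respectively four) terms of $\Delta$
contributes $2\Sigma/n$. The cross terms contribute $O(r)$, because $\bar\Phi=O(r)$
and, in the regular model, all row averages of $\Phi_t$ are $O(r)$. Thus the
entries of $\cE$ are $O(rn)$ on $\Omega$.

For \eqref{fine}, let $m_1=m(\sigma^1)$ and $m_2=m(\sigma^2)$. A direct expansion
shows that $\E[\Delta_{\sigma^1}\Delta_{\sigma^2}|\cG]$ equals
\[
P(x,x)+q^2-m_1^2P(\sigma^2,\sigma^2)-m_2^2P(\sigma^1,\sigma^1)
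\]
in the independent model, and
\begin{multline*}
2P(x,x)+2q^2-4m_2P(x,\sigma^1)-4m_1P(x,\sigma^2)\\
+2P(\sigma^1,\sigma^1)P(\sigma^2,\sigma^2)+2P(\sigma^1,\sigma^2)^2
\end{multline*}
in the regular model. On $\Omega$, all terms after the first two are $O(r^2)$.
Since $P(x,x)=q^2+r\,x^\top Jx/n$ and $\Sigma_{\sigma^1\sigma^2}=nq^2/2$, both
cases give \eqref{fine}.
\end{proof}

With these parameters and $\gamma=3/4$, the last term of \eqref{main} is at most
\begin{equation}\label{rem}
C\beta^{3/2}r^2n.
\end{equation}
For $\beta=r^{-1/2}$, the middle term is $O(\beta rn)$. Using \eqref{soft}, we
obtain a preliminary estimate, valid for every admissible family and every
$a\in\R^T$:
\begin{equation}\label{crude}
|\E\max(a+W)-\E\max(a+Z)|\le Cr^{1/2}n.
\end{equation}

To reach \eqref{goal}, we must show that the middle term of \eqref{main} is much
smaller than $rn$. We do this by applying \eqref{crude} to a system of two
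replicas and then using gauge symmetry. Fix $\cS\in\{\cS_0,\cS_1\}$, a sign and
$s\in(0,1)$, and put
\[
H_s=\pm\sqrt{1-s}\,H^J+\sqrt s\,H^G,\qquad \kappa=r^{5/12}.
\]
Applying \eqref{crude} conditionally on $G$, and then Lemma~\ref{l:sk}(c), we get
\begin{equation}\label{low}
\E\max_\cS H_s\ge(\Ps-Cr^{1/2})n.
\end{equation}

\begin{lemma}\label{l:gauge}
Let $u,v\in[-2,2]^n$ be measurable functions of $(\sigma^1,\sigma^2,G)$, defined
for all $\sigma^1,\sigma^2\in\{\pm1\}^n$. Suppose that they are unchanged when
their argument is replaced by $(\eta\sigma^1,\eta\sigma^2,G^\eta)$. Suppose also
that $m(u)=0$ and, in the regular model, $m(v)=0$. Then
\[
U:=\max_{\sigma^1,\sigma^2\in\cS}\{H_s(\sigma^1)+H_s(\sigma^2)+\kappa\,u^\top Jv\}
\quad\text{satisfies}\quad \E U\le(2\Ps+Cr^{1/2})n.
\]
\end{lemma}

\begin{proof}
Given $G$, the expression being maximized has the form $a_t+W_t$ for an admissible
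family indexed by $\cS^2$. By \eqref{crude}, we may replace $J$ by an independent
copy $\tilde G$ of $G$ at a cost $Cr^{1/2}n$. We also enlarge $\cS$ to
$\{\pm1\}^n$. Then $H_s$ becomes an SK Hamiltonian $H$.

Let $\eta$ be a uniform sign vector, independent of $(G,\tilde G)$. The pair
$(G^\eta,\tilde G^\eta)$ has the law of $(G,\tilde G)$. After the change of
variables $\sigma^i\mapsto\eta\sigma^i$, it remains to bound the mean of
\[
\max_{\sigma^1,\sigma^2}\{H(\sigma^1)+H(\sigma^2)+\kappa\,Q_{\sigma^1\sigma^2}\},
\qquad Q_{\sigma^1\sigma^2}:=(\eta u)^\top\tilde G(\eta v),
\]
where $H$, $u$ and $v$ do not depend on $\eta$. The event $\|\tilde G\|_{op}>3$
contributes $o(n)$. Outside it $|Q|\le12n$, so the maximum is attained on
$\mathcal N^2$, where
\[
\mathcal N:=\{\sigma:H(\sigma)\ge\max H-24\kappa n\}.
\]
For every $b>0$ we have $\log|\mathcal N|\le b\{F_b(H)-\max H+24\kappa n\}$. Taking
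$b=\kappa^{-1/2}$ in Lemma~\ref{l:sk}(b) gives
$\E\log|\mathcal N|\le C\kappa^{2/5}n$.

Given $(G,\tilde G)$, each $Q$ is a quadratic form $\eta^\top B\eta$ with
$\|B\|_{op}\le12$ and $|\tr B|\le4\sum_i|\tilde G_{ii}|$. The last sum has mean
$O(\sqrt n)$. The Hanson--Wright inequality (Rudelson and Vershynin (2013)) gives
\[
\mathbb P_\eta(|Q-\tr B|>z)\le2\exp\{-c\min(z^2/n,z)\}.
\]
Since $|\mathcal N|\le2^n$, a union bound shows that the conditional mean of
$\max_{\mathcal N^2}|Q-\tr B|$ is at most $C\sqrt{n\log(2|\mathcal N|)}$. By
Jensen's inequality, the mean we have to bound is at most
$2\E\max H+C\kappa^{6/5}n+o(n)$. This proves the lemma, as $\kappa^{6/5}=r^{1/2}$.
\end{proof}

\begin{lemma}\label{l:var}
Let $r^{-1/2}\le\beta\le r^{-3/5}$, and let $\langle\cdot\rangle_s$ refer to the
Gibbs measure of $H_s$ on $\cS$ at inverse temperature $\beta$. Then
\[
\beta\,|\E\langle x^\top Jx\rangle_s|\le Cr^{1/48}n/\sqrt s.
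\]
\end{lemma}

\begin{proof}
Let $y=J\one$ be the vector of normalized degree fluctuations. Since
$y\cdot\one=0$,
\begin{equation}\label{split}
x^\top Jx=\bar x^\top J\bar x+2q\,(y\cdot x).
\end{equation}
We treat the two terms separately.

\emph{The first term.} Let $U_\pm$ be the maxima in Lemma~\ref{l:gauge} with
$u=\pm\bar x$ and $v=\bar x$. Each of $U_+$, $U_-$ and $\max_\cS H_s$ changes by
$O(r)$ when one edge is resampled or two of the $V_k$ are swapped. Each is also a
$C\sqrt n$-Lipschitz function of the standard Gaussian variables that define $G$.
By the bounded differences inequality for product measures and for permutations
(McDiarmid (1989)) and by Gaussian concentration, their variances are $O(n)$. In
view of \eqref{low} and Lemma~\ref{l:gauge}, there is thus an event
$\Omega_s\subset\Omega$ of probability $1-o(1)$ on which
\[
\max_\cS H_s\ge(\Ps-Cr^{1/2})n,\qquad U_\pm\le(2\Ps+Cr^{1/2})n.
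\]
The set $\{H_s<\max_\cS H_s-n/\beta\}$ has Gibbs measure at most $2^ne^{-n}$.
Suppose that $\Omega_s$ occurs and that $\sigma^1,\sigma^2$ lie outside this set.
Since $1/\beta\le r^{1/2}$,
\[
|\bar x^\top J\bar x|\le\frac{\max(U_+,U_-)-H_s(\sigma^1)-H_s(\sigma^2)}\kappa
\le Cr^{1/12}n.
\]
Combining this with Lemma~\ref{l:disc}(b), we get
\[
|\bar x^\top J\bar x|\le Cn\{\min(r^{1/12},\delta^{4/3})+r^2\}
\le Cn(r^{1/48}\delta+r^2).
\]
In all remaining cases we use $|\bar x^\top J\bar x|\le4\sqrt d\,n$.
Lemma~\ref{l:sk}(a) then gives
\[
\beta\,\E\langle|\bar x^\top J\bar x|\rangle_s
\le Cr^{1/48}n/\sqrt s+C\beta r^2n+o(n)\le Cr^{1/48}n/\sqrt s.
\]

\emph{The second term.} In the regular model $y=0$, so consider the independent
model. Define $w=w(\sigma)$ by $w_i=\sigma_i(G\sigma)_i$. Given $J$, \eqref{cov}
shows that the covariance of $y\cdot w(\sigma^1)$ and $H^G(\sigma^2)$ is
$q\,(y\cdot x)$, which vanishes when $\sigma^1=\sigma^2$. By Gaussian integration
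by parts,
\begin{equation}\label{ibp}
\beta\,\E\langle q\,(y\cdot x)\rangle_s=-s^{-1/2}\,\E\langle y\cdot w\rangle_s.
\end{equation}
Let $L=r^{-1/18}$ and $\tilde w_i=w_i1_{\{|w_i|\le L\}}$. Since
$|w|\le\|G\|_{op}\sqrt n$, at most $\|G\|_{op}^2n/L^2$ coordinates are truncated.
The degrees are binomial, so $\E y_i^4\le C$. H\"older's inequality gives
\[
\E\max_\sigma|y\cdot(w-\tilde w)|
\le\E\Big[\Big(\sum_iy_i^4\Big)^{1/4}\Big(\frac{\|G\|_{op}^2n}{L^2}\Big)^{1/4}
\|G\|_{op}\sqrt n\Big]\le CL^{-1/2}n.
\]
The vector $w(\sigma^1)$ is invariant under the gauge transformation. Hence
Lemma~\ref{l:gauge} applies with $v=\one$ and
$u=\pm\{\tilde w(\sigma^1)-m(\tilde w(\sigma^1))\one\}/L$, for which
$u^\top Jv=\pm y\cdot\tilde w(\sigma^1)/L$. Taking $\sigma^1=\sigma^2=\sigma$ in
the definition of $U$ shows that
\[
\pm\kappa\,y\cdot\tilde w(\sigma)/L\le U-2H_s(\sigma)\qquad\text{for all }\sigma\in\cS.
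\]
We average this inequality and use $\langle H_s\rangle_s\ge\max_\cS H_s-n/\beta$
and \eqref{low}. The result is
$|\E\langle y\cdot\tilde w\rangle_s|\le CLr^{1/12}n$. Altogether,
\[
|\E\langle y\cdot w\rangle_s|\le C(Lr^{1/12}+L^{-1/2})n\le Cr^{1/36}n.
\]
By \eqref{split} and \eqref{ibp}, the proof is complete.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:cut}]
Apply Theorem~\ref{t:main} with $T=\cS$, $a=0$, $W=\pm H^J$, $Z=H^G$ and
$\gamma=3/4$, using the pair from Lemma~\ref{l:pair}. Let
$r^{-1/2}\le\beta\le r^{-3/5}$. Since $\one^\top J\one=0$, \eqref{fine} gives
\[
\E\langle\cE_{\sigma^1\sigma^1}-\cE_{\sigma^1\sigma^2}\rangle_s
=-\frac r4\,\E\langle x^\top Jx\rangle_s+O(r^2n),
\]
because the complement of $\Omega$ contributes only $o(n)$. By Lemma~\ref{l:var}
and \eqref{rem},
\[
|\E F_\beta(\pm H^J)-\E F_\beta(H^G)|
\le Cr+C(r^{49/48}+\beta r^2+\beta^{3/2}r^2)n\le Cr^{49/48}n.
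\]
Now \eqref{goal} follows from \eqref{zero} with $\beta=r^{-3/5}$ and from
Lemma~\ref{l:sk}(c). The maxima in \eqref{goal} have variance $O(n)$ by the
bounded differences inequality. So the same estimate holds for the maxima
themselves with probability $1-o(1)$.

By \eqref{cut},
\begin{align*}
\MaxBis&=\frac{nd}4+\frac{\sqrt d}2\max_{\cS_0}(-H^J)+o(1),\\
\MinBis&=\frac{nd}4-\frac{\sqrt d}2\max_{\cS_0}H^J+o(1).
\end{align*}
By Lemma~\ref{l:disc}(c), on $\Omega$ we also have
\[
\MaxBis\le\MaxCut\le\frac{nd}4+\frac{\sqrt d}2\max_{\cS_1}(-H^J).
\]
Since $\sqrt d\,r^{49/48}=d^{-1/96}$, all three assertions follow.
\end{proof}

\end{document}
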